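\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\RR}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\inp}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\normF}[1]{\lVert #1\rVert_{\rm F}}
\DeclareMathOperator{\sign}{sgn}
\DeclareMathOperator{\signrank}{signrk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\He}{He}

\title{Approximate Sign Rank Beyond the Logarithmic Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a super-logarithmic lower bound on the approximate sign-rank of explicit matrices. For every fixed $\epsilon<1/2$, the $\epsilon$-approximate sign-rank of the $2^m\times2^m$ Hadamard matrix is $\Omega_\epsilon(m^{1.005})$. The previous bound, due to Bindua, Hatami, Karimi, and Robere, was $\Omega_\epsilon(m)$, and their methods cannot exceed the logarithm of the matrix size. Our bound holds for every $n\times n$ sign matrix $A$, with $\log(n/\norm A)$ in place of $m$. It also applies to probabilistic sign-rank and to sign-rank rigidity.

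The lower bound follows from an approximation theorem. Under any product distribution, the sign pattern of a real matrix of rank $d$ is close in $L_2$ to a matrix of rank $\exp(O(d^{0.995}))$. No assumption is made on the magnitudes or the precision of the entries.

The proof has two ingredients. The first is a central limit theorem for inner products of random vectors whose coordinates may be highly dependent. The second is a protocol that handles entries spread over arbitrarily many scales.
\end{abstract}

\section{Introduction}

The \emph{sign-rank} of $A\in\{\pm1\}^{n\times n}$ is the least rank of a real matrix $M$ with $\sign M=A$, where $\sign$ acts entrywise and $\sign0=1$. It captures unbounded-error communication~\cite{PS}, and it is the dimension needed to realize the rows of $A$ as half-spaces. Forster~\cite{For} proved that it is at least $n/\norm A$, where $\norm A$ is the operator norm. This gives polynomial lower bounds for explicit matrices, but the argument breaks down when a constant fraction of the signs may be wrong.

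\paragraph{Approximate sign-rank.}
Chornomaz, Moran, and Waknine introduced a version of sign-rank that allows such errors.

\begin{definition}[\cite{CMW}]
The \emph{$\epsilon$-approximate sign-rank} $\signrank_\epsilon(A)$ is the least $d$ admitting vectors $v_1,\dots,v_n\in\RR^d$ with the following property. For each row $i$ and each distribution $\mu$ on the columns, some $u\in\RR^d$ has $\Pr_{j\sim\mu}[\sign\inp u{v_j}\ne A_{i,j}]\le\epsilon$.
\end{definition}

Bindua, Hatami, Karimi, and Robere~\cite{BHKR} bounded this quantity from below using VC dimension and monochromatic rectangles. They showed that it is $\Omega_\epsilon(n/\log^2n)$ for a random matrix. For explicit matrices their best bound is $\Omega_\epsilon(\log n)$, and neither of their two methods can give more. They call this the \emph{logarithmic barrier}.

\subsection{Our Results}

We break this barrier, by a power of $\log n$, for every fixed error below $1/2$.

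\subsubsection{A Spectral Lower Bound}

\begin{theorem}[Spectral lower bound]\label{thm:lower}
Let $\epsilon\in[0,1/2)$ and $A\in\{\pm1\}^{n\times n}$. Suppose that $M$ is a real matrix of rank at most $d$, where $d\ge1$, and that $\sign M$ differs from $A$ in at most $\epsilon n^2$ entries. Then
\[
d=\Omega_\epsilon\Bigl(\bigl(\log(n/\norm A)\bigr)^{1.005}\Bigr).
\]
In particular, this lower bound holds for $\signrank_\epsilon(A)$.
\end{theorem}

The last assertion follows by taking $\mu$ uniform in every row. The previous spectral bound was $\Omega_\epsilon(\sqrt{\log(n/\norm A)/\log\log n})$~\cite{BHKR}.

The theorem also covers the \emph{$\epsilon$-probabilistic sign-rank}~\cite{AW,KMS}. This is the least $d$ for which a random matrix of rank at most $d$ gets the sign of each entry right with probability at least $1-\epsilon$. Some outcome of that random matrix has at most $\epsilon n^2$ wrong signs.

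\subsubsection{The Hadamard matrix}

The Hadamard matrix $H_m(x,y)=(-1)^{\sum_ix_iy_i}$, with $x,y\in\{0,1\}^m$, has operator norm $2^{m/2}$.

\begin{corollary}
For every $\epsilon\in[0,1/2)$, the $\epsilon$-approximate and $\epsilon$-probabilistic sign-ranks of $H_m$ are $\Omega_\epsilon(m^{1.005})$. After any change to an $\epsilon$ fraction of its entries, $H_m$ still has sign-rank $\Omega_\epsilon(m^{1.005})$.
\end{corollary}

To our knowledge, these are the first super-logarithmic bounds for an explicit matrix in any of these three senses.

\subsubsection{Low-Rank Approximation of Sign Patterns}

Theorem~\ref{thm:lower} is a consequence of the following property of all low-rank real matrices.

\begin{theorem}[Approximation theorem]\label{thm:approx}
Let $\eta>0$, and let $M$ be a real matrix of rank at most $d$, where $d\ge1$. For all distributions $\mu$ on the rows and $\nu$ on the columns, there is a real matrix $G$ with
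\[
\rank G\le\exp\bigl(O_\eta(d^{0.995})\bigr)
\qquad\text{and}\qquad
\Ex_{\mu\times\nu}(\sign M-G)^2\le\eta .
\]
\end{theorem}

The packing lemma for VC classes~\cite{Hau} gives rank $\exp(O_\eta(d))$, by clustering the rows. That estimate leads only to logarithmic lower bounds, so what matters here is that the exponent is sublinear in $d$.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Apply Theorem~\ref{thm:approx} with uniform $\mu,\nu$ and $\sqrt\eta=1/2-\epsilon$. Then $\Ex[AG]\ge1-2\epsilon-\sqrt\eta=1/2-\epsilon$, and $\Ex G^2\le4$. By the duality between the operator norm and the trace norm,
\[
\tfrac12-\epsilon\le\Ex[AG]\le\frac{\norm A}{n}\sqrt{\rank G}\,\sqrt{\Ex G^2}.
\]
Hence $\log(n/\norm A)=O_\epsilon(d^{0.995})$, and $1/0.995>1.005$.
\end{proof}

\subsection{Technical Overview}

We write $\mu\times\nu$ as a mixture of product distributions, called pieces, while revealing only $d^{1-\Omega(1)}$ bits of information about the row and the column. On most pieces, $\sign M$ will be close to a matrix of rank $d^{O(1)}$. Averaging over the pieces then gives $G$.

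\subsubsection{A Central Limit Theorem for Inner Products}

Suppose first that $M=\inp uv$, where $u$ and $v$ are bounded and the entries of interest are at least $d^{-O(1)}$ in size. If the entries on a piece are nearly Gaussian, then a polynomial of bounded degree approximates their signs. We obtain such pieces from the following notion.

\begin{definition}
Let $T=d^{-1/15}$. A random vector $w$ of dimension at most $2d$ is \emph{regular} if $\Ex ww^\top=I$ and, for every symmetric $A$ with $\norm A\le1/4$,
\[
\log\Ex\exp\bigl(T(w^\top Aw-\Tr A)\bigr)\le4T\normF A^2 .
\]
\end{definition}

Any bounded distribution splits into pieces that are regular after a change of basis, at a cost of about $Td$ bits. The coordinates of a regular vector can be far from independent, but inner products do not detect this.

\begin{theorem}[Central limit theorem]\label{thm:clt}
Let $w,w'$ be independent regular vectors of the same dimension. Let $0\le\sigma_l\le2d^{-7/15}$ and $\sum_l\sigma_l^2=1$. As $d\to\infty$, each moment of $\sum_l\sigma_lw_lw'_l$ converges to the corresponding standard Gaussian moment, uniformly in $w,w',\sigma$.
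\end{theorem}

The reason is as follows. A large higher-order correlation in $w$ would let us turn a very noisy observation of $w$ into a quadratic form that is unusually large at $w$. Regularity says that finding such a form requires more information than the observation contains.

\subsubsection{Entries on Many Scales}

In general, the entries of $M$ can occupy arbitrarily many scales. After Forster's normalization, only about a $1/d$ fraction of them need lie at the top scale. Determining the signs one scale at a time could therefore take $d$ steps and $d$ bits.

We save by not sending most of these bits. The row player simulates many steps privately and obtains a set $D$ of columns whose signs her messages would determine. In each step she compares her row with independent copies of it. By symmetry among the copies, $D$ turns out to be correlated with a low-dimensional subspace. The players can test cheaply whether the column has a component in that subspace, and the messages are sent only when the rare answer ``yes'' occurs. If some message is too long to be used in this way, then it exposes many entries on a single scale, and the central limit theorem applies instead.

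\subsection{Related works and open questions}

\paragraph{Rigidity.}
Alman~\cite{Alm} recently proved that changing one percent of the entries of $H_m$ leaves its rank over $\mathbb F_3$ at least $\Omega(m^2)$. This was the first super-logarithmic bound for an explicit matrix at constant error. It concerns rank over a fixed finite field and does not imply a bound for real sign patterns.

\paragraph{Learning half-spaces.}
Alman, Patel, and Servedio~\cite{APS} combine Forster's transform with Gaussian rounding to find a region of mass $2^{-\widetilde O(\sqrt d)}$ on which a half-space is nearly constant. In our setting such a region could consist entirely of errors, so we need pieces that cover almost all of the distribution.

\paragraph{Sources of the techniques.}
Information-efficient decompositions of measures were studied by Eldan~\cite{Eld}. Our subspace test is a form of the Gaussian rounding used for the log-rank problem~\cite{Lov,Rot}. The symmetry argument resembles the inference-dimension method of Kane, Lovett, Moran, and Zhang~\cite{KLMZ}. The saving over $d$ steps is inspired by the protocol of Babai, Frankl, and Simon~\cite{BFS} for disjointness under product distributions.

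\paragraph{Larger lower bounds.}
We do not solve the problem, posed in~\cite{BHKR}, of proving an explicit lower bound that is polynomial in $n$. A solution would have strong consequences. Sample $O(\delta^{-2}\log n)$ matrices from a probabilistic representation and concatenate their column vectors. This shows that $\signrank_{\epsilon+\delta}$ is at most $O(\delta^{-2}\log n)$ times the $\epsilon$-probabilistic sign-rank. By~\cite{AW}, a polynomial bound would then give exponential lower bounds for depth-two threshold circuits.

For the Hadamard matrix, the best upper bound is $m^{O(\sqrt m\log(1/\epsilon))}$~\cite{BHKR}. We have not optimized our exponents, and the following question remains open.

\begin{problem}
Can $d^{0.995}$ be replaced by $d^{1/2+o(1)}$ in Theorem~\ref{thm:approx}? This would give $\signrank_\epsilon(H_m)\ge m^{2-o(1)}$.
\end{problem}

\paragraph{Organization.}
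Section~\ref{sec:basic} introduces decompositions. Section~\ref{sec:clt} proves Theorem~\ref{thm:clt}, and Section~\ref{sec:bounded} applies it to bounded matrices. Section~\ref{sec:main} treats arbitrary matrices and proves Theorem~\ref{thm:approx}.

\section{Basic properties of decompositions}\label{sec:basic}

Logarithms are natural, $|\cdot|$ is the Euclidean norm, and $d$ is a sufficiently large integer.

Let $x\sim\mu$ and $y\sim\nu$ be independent and finitely supported. A \emph{decomposition} is a random label $\omega$, jointly distributed with $(x,y)$, such that $x$ and $y$ are independent given $\omega$. Its \emph{pieces} are the conditional distributions $\mu_\omega\times\nu_\omega$. The \emph{mass} of a family of pieces is the probability of the corresponding labels. The \emph{cost} is
\[
I(x,y;\omega)=\Ex_\omega\KL(\mu_\omega\times\nu_\omega\,\|\,\mu\times\nu).
\]
We use the following standard facts.
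\begin{itemize}
\item If the pieces are decomposed further, the cost increases by the average cost of the refinements.
\item Revealing a possibly randomized function of $x$ alone, or of $y$ alone, costs at most its entropy. Revealing randomness independent of $(x,y)$ costs nothing.
\item For any distribution $Q$ on labels, the cost is at most $\Ex_{x,y}\KL(\mathrm{law}(\omega\mid x,y)\,\|\,Q)$.
\item By Carath\'eodory's theorem, finitely many of the pieces can be reweighted to give a decomposition with the same cost and the same mass on a given family of pieces.
\end{itemize}

Fix $\eta\in(0,1/100)$. Implied constants may depend on $\eta$. The next lemma fixes a second constant $k$ for the rest of the paper.

\begin{lemma}\label{lem:gauss}
There is an integer $k\ge2$ such that the following holds with $\zeta=1/k$. Let $X=a+Y+E$, where $a\in\RR$, $\Ex E^2\le\zeta^2$, and the first $k$ moments of $Y$ are within $\zeta$ of the standard Gaussian moments. Then $\Pr[|X|\le\zeta]\le\eta$, and $\Ex(\sign X-p(Y))^2\le\eta$ for some polynomial $p$ of degree less than $k$.
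\end{lemma}

\begin{proof}
Otherwise take a counterexample for each $k$, and pass to a subsequence along which $a_k\to a\in[-\infty,\infty]$. Let $Z$ be a standard Gaussian. By the method of moments, $(Y_k,\sign X_k)$ converges in distribution to $(Z,\sign(a+Z))$, and $\Pr[|X_k|\le1/k]\to0$. Polynomials are dense in Gaussian $L_2$, so some $p$ has $\Ex(\sign(a+Z)-p(Z))^2<\eta$. Since all moments of $Y_k$ converge, this $p$ works for large $k$, a contradiction.
\end{proof}

\begin{definition}
A piece is \emph{settled} for $M$ if some matrix $G$ of rank at most $d^k$ satisfies $\Ex(\sign M-G)^2\le20\eta$ on that piece.
\end{definition}

\section{Proof of the central limit theorem}\label{sec:clt}

\subsection{Preliminaries}

\paragraph{Notation.}
Write $\xi\prec b$ if $(\Ex|\xi|^p)^{1/p}\le d^{o(1)}b$ for every fixed $p$. All estimates in this section are uniform over regular vectors, weights $\sigma$, index sets, and tensors. They may depend on fixed parameters such as $p$ and the order of a tensor.

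If $\xi\prec b$ and $\beta>0$ is fixed, then $\Pr[|\xi|>d^\beta b]$ decays faster than every power of $d$. Bounds of this form can be multiplied, and they are preserved by maxima over $d^{O(1)}$ variables.

A distribution $\pi$ is \emph{mild} with respect to $\mu$ if $\pi\le d^C\mu$ for a fixed $C$. We use two facts.
\begin{itemize}
\item[(M1)] If $\xi\prec b$ under $\mu$, then $\xi\prec b$ under every mild $\pi$. This follows from H\"older's inequality.
\item[(M2)] If $\xi\prec d^{O(1)}b$ under $\mu$, and $|\Ex_\pi\xi|\le d^{o(1)}b$ for every mild $\pi$, then $\xi\prec b$. Indeed, if $\{\xi>d^\beta b\}$ or $\{-\xi>d^\beta b\}$ had probability at least $d^{-C}$, conditioning on it would contradict the hypothesis.
\end{itemize}

Applying regularity to $\pm A/(4\normF A)$ shows that, for every symmetric $A$,
\begin{equation}\label{eq:quad}
w^\top Aw-\Tr A\prec\normF A/T .
\end{equation}

\paragraph{Matrix chaos.}
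A \emph{flattening} of a tensor is the matrix obtained by dividing its slots into two groups. We need the iterated noncommutative Khintchine inequality.

\begin{theorem}[\cite{HP}; see \cite{BLNH}]\label{thm:nck}
Let $J$ be a tensor of order $r\ge2$ with all dimensions at most $2d$. Let $A$ be the matrix obtained by contracting slots $3,\dots,r$ with independent standard Gaussian vectors. Then $\Ex\norm A$ is at most $O_r((\log d)^{r/2})$ times the largest operator norm of a flattening of $J$ that separates slots $1$ and $2$.
\end{theorem}

In any normed space, all moments of the norm of a Gaussian polynomial of fixed degree are equivalent~\cite{Bor}. So the same bound holds for every fixed moment of $\norm A$, and also $\normF A\prec\normF J$.

We also use the Donsker--Varadhan inequality $\Ex_Pf\le\KL(P\|Q)+\log\Ex_Qe^f$.

\subsection{Proof of Theorem~\ref{thm:clt}}

Put $\kappa=2d^{-7/15}$, so that $\kappa/T=2d^{-2/5}$. Define $a_l=\sqrt{\sigma_l}\,w_l$ and $a'_l=\sqrt{\sigma_l}\,w'_l$. Since $\sum_l\sigma_l\le\sqrt{2d}$, \eqref{eq:quad} gives $|a|^2\prec\sqrt d$. Set
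\[
s_1=d^{-1/5},\qquad s_2=d^{-2/5},\qquad s_j=d^{-1/20}\quad(j\ge3).
\]
We prove the following statement by induction on $j$.
\begin{itemize}
\item[$(\mathrm S_j)$] For all disjoint index sets $I_1,\dots,I_j$ and every tensor $B$, we have $\inp B{a_{I_1}\otimes\dots\otimes a_{I_j}}\prec s_j\normF B$.
\end{itemize}
For $j=1$, apply \eqref{eq:quad} to the quadratic form $\inp B{a_{I_1}}^2$. Its trace and Frobenius norm in the variable $w$ are at most $\kappa\normF B^2$. For $j=2$, the form has trace zero and Frobenius norm at most $\kappa\normF B$, and \eqref{eq:quad} applies again.

\begin{lemma}\label{lem:moments}
Suppose $(\mathrm S_1),\dots,(\mathrm S_j)$ hold. Let $w,w'$ be independent, each with a distribution that is mild with respect to a regular one. For an index set $I$, let $Y_I=\sum_{l\in I}a_la'_l$. Then $\Ex Y_I^i=O(1)$ for every even $i\le j$. If $(\mathrm S_j)$ holds for all $j$, then Theorem~\ref{thm:clt} holds.
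\end{lemma}

\begin{proof}
Let $e_i$ and $p_i$ be the elementary symmetric polynomials and the power sums of the numbers $a_la'_l$, $l\in I$.

Colour the indices at random with $i$ colours, and let $I_1,\dots,I_i$ be the colour classes. A given $i$-set receives all colours with probability $i!/i^i$. By $(\mathrm S_i)$ and (M1), for $1\le i\le j$,
\[
\sum_{|S|=i}\Bigl(\Ex\prod_{l\in S}a_l\Bigr)^2\le\frac{i^i}{i!}\max_{I_1,\dots,I_i}\normF{\Ex\,a_{I_1}\otimes\dots\otimes a_{I_i}}^2\le d^{o(1)}s_i^2 .
\]
The same holds for $a'$. Independence and Cauchy--Schwarz give $\Ex e_i=o(1)$.

We next estimate the power sums under the regular distributions; (M1) transfers the estimates to mild ones. By \eqref{eq:quad}, $w_l^2\prec1/T$, and likewise for $w'$. Apply \eqref{eq:quad} first in $w$ and then in $w'$, using $\sum_l\sigma_l^4\le\kappa^2$. This gives
\[
p_2-\sum_{l\in I}\sigma_l^2\prec\kappa/T^2=2d^{-1/3}.
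\]
Also $\max_l|a_la'_l|\prec\kappa/T$, so $p_i\prec d^{-2/5}$ for $i\ge3$.

Newton's identities give
\[
i!\,e_i=Y_I^i+\sum_{r\le i-2}c_{i,r}Y_I^r ,
\]
where each $c_{i,r}$ is a fixed polynomial in $p_2,\dots,p_i$. These coefficients are $O(1)$ except with superpolynomially small probability, and $Y_I\prec\sqrt d$. For even $i\le j$ it follows that $\Ex Y_I^i=O(1+\Ex Y_I^{i-2})$, which proves the first assertion.

Now let $I$ be the set of all indices. When $p_2=1$ and $p_3=p_4=\dots=0$, the right side of Newton's identity is the Hermite polynomial $\He_i(Y_I)$. All moments of $Y_I$ are bounded, so $\Ex\He_i(Y_I)=i!\,\Ex e_i+o(1)=o(1)$ for every $i\ge1$. This is the convergence of moments.
\end{proof}

\paragraph{The inductive step.}
Let $j\ge3$, and assume $(\mathrm S_i)$ for all $i<j$. Let $\mu$ be the regular distribution of $w$, and let $\pi$ be mild. Put
\[
J=\Ex_\pi\,a_{I_1}\otimes\dots\otimes a_{I_j},\qquad N=\normF J .
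\]
By (M2), it suffices to show that $N\le d^{-1/20+o(1)}$.

Draw $w\sim\pi$, and let $z=\sqrt t\,a+g$, where $t=d^{1/5}$ and $g$ is an independent standard Gaussian vector. Let $A=A(z)$ be $t^{-(j-2)/2}$ times the contraction of $J$ with $z_{I_3},\dots,z_{I_j}$. The index sets are disjoint, so averaging over $g$ gives
\begin{equation}\label{eq:unbiased}
\Ex\bigl[a_{I_1}^\top Aa_{I_2}\bigr]=N^2 .
\end{equation}

\paragraph{Norms of $A$.}
We claim that
\begin{equation}\label{eq:norms}
\normF A\prec N\qquad\text{and}\qquad\norm A\prec d^{-2/5}.
\end{equation}
For $S\subseteq\{3,\dots,j\}$, let $J_S$ be the contraction of $J$ with the vectors $a_{I_i}$, $i\in S$. It has order $r=j-|S|$. Let $A_S$ be obtained from $J_S$ by contracting the remaining slots $i\ge3$ with $g_{I_i}$. Then $A=\sum_St^{-(r-2)/2}A_S$.

Applying $(\mathrm S_{|S|})$ to each entry of $J_S$ and using Minkowski's inequality gives $\normF{J_S}\prec N$. (For $S=\emptyset$ this is trivial.) Hence $\normF{A_S}\prec N$, which proves the first bound.

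For the second, split the slots of $J_S$ into nonempty groups of sizes $r_1$ and $r_2$. Let $B,B'$ be unit tensors on these groups, and write $B(a')$, $B'(a')$ for the associated multilinear forms. With $w'\sim\pi$ independent,
\[
\inp{J_S}{B\otimes B'}=\Ex_{a'}\Bigl[B(a')B'(a')\prod_{i\in S}\inp{a_{I_i}}{a'_{I_i}}\Bigr].
\]
By induction, $B(a')B'(a')\prec s_{r_1}s_{r_2}$, uniformly in $B,B'$. The expectation over $a'$ of the absolute value of the product over $S$ is at most
\[
\Theta(a)=\sum_{i=3}^j\Ex_{a'}\bigl(1+|\inp{a_{I_i}}{a'_{I_i}}|\bigr)^{j-2}.
\]
One of $j-2$ and $j-1$ is even. So Lemma~\ref{lem:moments} shows that $\Theta$ has bounded mean under every mild distribution, and (M2) gives $\Theta\prec1$.

Split the expectation according to whether $|B(a')B'(a')|\le d^\beta s_{r_1}s_{r_2}$. For any fixed $\beta,C>0$ we obtain, for all $B,B'$,
\[
|\inp{J_S}{B\otimes B'}|\le d^\beta s_{r_1}s_{r_2}\Theta(a)+d^{-C}(1+|a|)^j .
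\]
Thus this flattening has operator norm $\prec s_{r_1}s_{r_2}$. By Theorem~\ref{thm:nck},
\[
\norm A\prec\max_{r_1,r_2\ge1}t^{-(r_1+r_2-2)/2}s_{r_1}s_{r_2}.
\]
For $r_1+r_2=2,3,4$, the terms are at most $d^{-2/5}$, $d^{-7/10}$, and $d^{-9/20}$, respectively. For $r_1+r_2\ge5$, they are at most $d^{-3/10}d^{-1/10}$. This proves \eqref{eq:norms}.

\paragraph{The information bound.}
Let $P$ be the joint distribution of $(w,z)$, and let $Q$ be the product of $\mu$ and the distribution of $z$. Then
\[
\KL(P\|Q)=I(w;z)+\KL(\pi\|\mu)\le\tfrac t2\Ex_\pi|a|^2+O(\log d)\le d^{7/10+o(1)}.
\]
Fix $\beta\in(0,1/15)$. Replace $A(z)$ by zero whenever $\norm A>d^{\beta-2/5}$ or $\normF A>d^\beta N$. By \eqref{eq:norms}, this changes \eqref{eq:unbiased} by $O(1/d)$.

For fixed $z$, the form $a_{I_1}^\top Aa_{I_2}$ is a quadratic form in $w$ of trace zero. Its operator and Frobenius norms are at most $\kappa$ times those of $A$. Multiplied by $\lambda=d^{2/5-\beta}/(4\kappa)$, it has operator norm at most $1/4$. Regularity and the Donsker--Varadhan inequality give
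\[
T\lambda\bigl(N^2-O(1/d)\bigr)\le d^{7/10+o(1)}+4T\lambda^2\kappa^2d^{2\beta}N^2 .
\]
Now $4\lambda\kappa^2d^{2\beta}=2d^{\beta-1/15}\le1/2$ and $T\lambda=d^{4/5-\beta}/8$. Hence $N^2\le d^{-1/10+\beta+o(1)}$. Since $\beta$ can be arbitrarily small, $(\mathrm S_j)$ follows. Lemma~\ref{lem:moments} now proves Theorem~\ref{thm:clt}.\qed

\section{Decomposing bounded matrices}\label{sec:bounded}

\paragraph{Regular pieces.}
We first show that regularity can be obtained cheaply.

\begin{lemma}\label{lem:reg}
Let $u$ be a finitely supported random vector of dimension at most $2d$, with $|u|\le5$, and let $0<\rho\le1/2$. There is a randomized function of $u$, of entropy $O(Td\log(1/\rho))$, such that the following holds conditionally on each of its values. If $S=\Ex uu^\top$, and $\Pi$ projects onto the eigenvectors of $S$ with eigenvalue at least $\rho$, then $S^{-1/2}\Pi u$ is regular in the range of $\Pi$.
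\end{lemma}

\begin{proof}
Let the positive definite matrix $B$ maximize
\[
\Phi(B)=T\log\det B-T\rho\Tr B+\log\Ex e^{-Tu^\top Bu}.
\]
The maximum exists because $\Phi\to-\infty$ when an eigenvalue of $B$ tends to $0$ or $\infty$. Let $\Ex'$ denote expectation under the distribution reweighted by $e^{-Tu^\top Bu}$, and put $S=\Ex'uu^\top$.

At the maximum, $B^{-1}=S+\rho I$. So $\widetilde w=B^{1/2}u$ has $\Ex'\widetilde w\widetilde w^\top=I-\rho B$. For symmetric $A$ with $\norm A\le1/2$, the inequality $\Phi(B^{1/2}(I-A)B^{1/2})\le\Phi(B)$ rearranges to
\[
\log\Ex'\exp\bigl(T(\widetilde w^\top A\widetilde w-\Ex'\widetilde w^\top A\widetilde w)\bigr)\le T\bigl(-\log\det(I-A)-\Tr A\bigr)\le T\normF A^2 .
\]
The vector $S^{-1/2}\Pi u$ has second moment matrix $I$. It is the image of $\widetilde w$ under a linear map of norm at most $\sqrt2$. It is therefore regular.

Since $B\preceq I/\rho$ and $\Phi(B)\ge\Phi(I)$, we have $\Ex e^{-Tu^\top Bu}\ge e^{-K}$ with $K=O(Td\log(1/\rho))$. Accept $u$ with probability $e^{-Tu^\top Bu}$. If it is rejected, repeat the construction for the conditional distribution. The index of the accepting round has mean at most $e^K$, and hence entropy at most $K+1$.
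\end{proof}

\begin{proposition}\label{prop:bounded}
Let $u,v\in\RR^{d+1}$ be independent and finitely supported, with $|u|,|v|\le4$. Let $X=\inp uv$, and let $\gamma=d^{-C}$ for a constant $C>0$. There is a decomposition of cost $O(d^{14/15}\log^2d)$, some of whose pieces are called \emph{large}, with these properties.
\begin{itemize}
\item[(a)] The probability that $|X|\ge\gamma$ and the piece is not large is $O(d^{-4})$.
\item[(b)] On each large piece, $\Pr[|X|\le\gamma d^{-5}]\le\eta$, and $\Ex(\sign X-G)^2\le\eta$ for some $G$ of rank at most $d^k$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $\theta=\gamma d^{-4}$, $\rho=(\theta/d^2)^2$, and $q=\lceil d^{14/15}\rceil$. We refine the pieces in rounds.

\paragraph{One round.}
Apply Lemma~\ref{lem:reg} to $(u,1)$ and to $(v,1)$. On a resulting piece, let $X$ have mean $a$ and variance $F^2$. If $F\le\theta$, stop and call the piece \emph{narrow}.

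Otherwise, view $X-a$ as a bilinear form in $(u,1)$ and $(v,1)$, of norm at most $16$. Project both vectors as in Lemma~\ref{lem:reg} and take a singular value decomposition. Regularity is preserved by rotations and by dropping coordinates. We obtain
\[
X-a=\sum_l\sigma_lw_lw'_l+E_0,\qquad\sigma_1\ge\sigma_2\ge\dots\ge0,
\]
where $w,w'$ are independent and regular, $|w|,|w'|\le5/\sqrt\rho$, and $\norm{E_0}_{L_2}\le160\sqrt\rho$. The terms are orthogonal in $L_2$, so $\sum_l\sigma_l^2\le F^2$. Put $b^2=\sum_{l>q}\sigma_l^2$.

Suppose that $b^2\ge(1-\zeta^2/2)F^2$, with $\zeta$ from Lemma~\ref{lem:gauss}. Let $Y=b^{-1}\sum_{l>q}\sigma_lw_lw'_l$. Its coefficients are at most $F/(b\sqrt q)\le2d^{-7/15}$, and $X/b=a/b+Y+E$ with $\Ex E^2\le\zeta^2$. By Theorem~\ref{thm:clt}, Lemma~\ref{lem:gauss} applies to $X/b$. Since $\zeta b\ge\gamma d^{-5}$ and $Y$ has rank at most $d+2$, property (b) holds with $G=p(Y)$. Stop and call the piece large.

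In the remaining case, reveal $w_1,\dots,w_q$ and $w'_1,\dots,w'_q$ to precision $\rho$. This costs $O(q\log d)$ and determines $\sum_{l\le q}\sigma_lw_lw'_l$ to within $11qF\sqrt\rho$. The average variance of $X$ on the new pieces is thus at most
\[
\bigl(b+160\sqrt\rho+11qF\sqrt\rho\bigr)^2\le(1-\zeta^2/4)F^2 .
\]
These pieces go on to the next round.

\paragraph{Termination.}
Refinement never increases the average variance. So the mass-weighted sum of the variances of the continuing pieces shrinks by a factor $1-\zeta^2/4$ in each round. After $O(\log d)$ rounds it is at most $\theta^2d^{-4}$. The continuing pieces with $F>\theta$ then have mass at most $d^{-4}$, and we declare them not large. The others are narrow.

Call a narrow piece large if $|a|\ge\gamma d^{-2}$. On such a piece, $|X-a|<|a|/2$ with probability at least $1-4d^{-4}$, so (b) holds with $G=\sign a$. On any other narrow piece, $\Ex X^2\le2\gamma^2d^{-4}$, which gives (a). Each round costs $O(d^{14/15}\log d)$.
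\end{proof}

If $u$ and $v$ are functions of independent variables $x$ and $y$, we generate the label from $(u,v)$. This gives a decomposition for $(x,y)$ with the same cost.

\section{Proof of the approximation theorem}\label{sec:main}

Adding a sufficiently small positive constant to $M$ removes its zero entries, preserves $\sign M$, and increases the rank by at most one. So we assume that $M$ has rank at most $d$ and no zero entries. We write $M(x,y)=\inp{u_x}{v_y}$, and often refer to $u=u_x$ as a row and to $v=v_y$ as a column.

\subsection{Preliminaries}

\paragraph{Isotropic position.}
We use the following form of the Forster--Barthe theorem~\cite{For,Bar}.

\begin{theorem}[{\cite[Proposition 7.1]{DTK}}]\label{thm:forster}
Let $\nu$ be a finitely supported distribution on $\RR^d\setminus\{0\}$. There are a subspace $V$ of dimension $d'\ge1$ with $\nu(V)\ge1/(2d)$, and an invertible linear map $\Gamma\colon V\to\RR^{d'}$, with the following property. Conditionally on $v\in V$, the second moment matrix of $\Gamma v/|\Gamma v|$ has all eigenvalues in $[1/(2d'),2/d']$.
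\end{theorem}

The cited statement is for multisets, with sharper constants. The version above follows by approximating the weights of $\nu$ by rationals. In the rest of this subsection, the columns are unit vectors in $\RR^{d'}$, where $d'\le d$.

\paragraph{Rows near a subspace.}
Let $U$ be a subspace of dimension at most $\ell$, where $1\le\ell\le d$. Write a row as $u=u_U+\lambda r$, where $u_U$ is its projection onto $U$ and $\lambda$ is its distance from $U$. The \emph{residual} $r$ is a unit vector if $\lambda>0$, and we set $r=0$ otherwise.

Let $b_u(v)$ be $\inp{u_U}v/\lambda$ clipped to $[-2,2]$. If $\lambda=0$, let $b_u(v)=2\sign\inp uv$. Define
\[
X_u(v)=b_u(v)+\inp rv .
\]
Then $X_u(v)$ has the same sign as $\inp uv$. For $0<\gamma\le1$, call $(u,v)$ \emph{$\gamma$-visible} if $|\inp uv|\ge\gamma\lambda$. In that case $|X_u(v)|\ge\gamma$.

\begin{lemma}\label{lem:classes}
For any $\nu$, the rows can be divided into $\exp(O(\ell\log d))$ classes, each with a function $q$ from the columns to $[-2,2]$, so that the following holds. For every row $u$ in a class, $|q(v)-b_u(v)|\le d^{-20}$ outside a set of columns of measure at most $d^{-10}$.
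\end{lemma}

We call the excluded pairs $(u,v)$ \emph{exceptional}.

\begin{proof}
This is Dudley's packing argument~\cite{Dud}. Let $q_u(v)$ be $b_u(v)$ rounded down to a multiple of $d^{-20}$. Take a maximal family $\mathcal Q$ of these functions in which any two differ on measure more than $d^{-10}$. A random sample of $s=O(d^{10}\log(2|\mathcal Q|))$ columns distinguishes all members with positive probability.

On this sample, $q_u$ is determined by the signs of $O(sd^{20})$ linear forms in $(u_U,\lambda)$, a point of a space of dimension at most $\ell+1$. Hence $|\mathcal Q|\le O(sd^{20})^{\ell+1}$, which gives $\log|\mathcal Q|=O(\ell\log d)$. By maximality, every $q_u$ agrees with some member of $\mathcal Q$ outside measure $d^{-10}$.
\end{proof}

\begin{lemma}\label{lem:settle}
Every product distribution has a decomposition of cost $O(d^{14/15}\log^2d+\ell\log d)$ such that the probability that $(u,v)$ is $d^{-9}$-visible and its piece is not settled is $O(d^{-4})$.
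\end{lemma}

\begin{proof}
Reveal the class of $u$ from Lemma~\ref{lem:classes}. Apply Proposition~\ref{prop:bounded}, with $\gamma=d^{-10}$, to
\[
X=q(v)+\inp rv=\inp{(r,1)}{(v,q(v))}.
\]
On non-exceptional pairs, $|X-X_u(v)|\le d^{-20}$. The pieces on which exceptional pairs have probability more than $\eta$ have mass $O(d^{-10})$. On every other large piece, $\Pr[\sign X\ne\sign M]\le2\eta$, so $\Ex(\sign M-G)^2\le18\eta$ and the piece is settled. Finally, a non-exceptional $d^{-9}$-visible pair has $|X|\ge\gamma$, so property (a) finishes the proof.
\end{proof}

\paragraph{Thin vectors.}
Given $\delta>0$, call a unit vector $r$ \emph{thin} if $\Pr_{v\sim\nu}[|\inp rv|\ge d^{-3}]\le\delta$, and \emph{thick} otherwise. The zero vector counts as thin.

\begin{lemma}\label{lem:thin}
If $\Ex vv^\top\succeq I/(2d')$ and $\delta\ge1/d$, then the thin vectors have a $(d^{-2}/8)$-net of size $\exp(O(\delta d\log^2d))$.
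\end{lemma}

\begin{proof}
Let $\mathcal N$ be a maximal $(d^{-2}/8)$-separated set of thin unit vectors. Sample $s=\lceil100d\log d\rceil$ columns $v_1,\dots,v_s$. By the matrix Chernoff bound~\cite{Tro}, $\sum_iv_iv_i^\top\succeq sI/(4d')$ except with probability at most $d'e^{-s/(16d')}<1/10$. By Markov's inequality, with probability at least $1/2$, at least half of the vectors $r\in\mathcal N$ have $|\inp r{v_i}|\ge d^{-3}$ for at most $4\delta s$ indices. Fix a sample with both properties.

Encode these vectors by rounding each $\inp r{v_i}$ towards zero to a multiple of $d^{-3}$. Two vectors with the same code are within distance $4d^{-5/2}<d^{-2}/8$, so the encoding is injective. Each code has at most $4\delta s$ nonzero entries, so there are $\exp(O(\delta s\log d))$ codes. Add the zero vector to $\mathcal N$ to get the net.
\end{proof}

\paragraph{Comparing several rows.}

\begin{lemma}\label{lem:copies}
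Let $u_0,\dots,u_\ell$ be rows, and let $\lambda_j$ be the distance of $u_j$ from the span of the others. If a unit vector $w$ in their span has $|\inp wv|\ge\gamma$, then $|\inp{u_j}v|\ge\gamma\lambda_j/(\ell+1)$ for some $j$.
\end{lemma}

\begin{proof}
We may assume that every $\lambda_j$ is positive. Write $w=\sum_jc_ju_j$. Then $|c_j|\lambda_j\le|w|=1$, so $\gamma\le\sum_j|\inp{u_j}v|/\lambda_j$.
\end{proof}

\subsection{The key step}

The next lemma settles some mass at a cost per unit mass that is sublinear in $d$.

\begin{lemma}\label{lem:key}
Let $g=d^{1/150}$. For every product distribution, there are $h=\Omega(d^{-2})$ and a decomposition of cost $O(h\,d\log^2d/g)$ whose settled pieces have mass at least $h$.
\end{lemma}

\begin{proof}
Take $V$ from Theorem~\ref{thm:forster}, and let $p=\nu(V)$. Revealing whether $v\in V$ costs at most $p\log(e/p)=O(p\log d)$. So it suffices to prove the lemma on the piece $v\in V$, with the stronger guarantee $h=\Omega(g/d)$.

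Changing coordinates and rescaling the columns by positive numbers does not affect $\sign M$. We may thus assume that the columns are unit vectors in $\RR^{d'}$, and that $\Sigma=d'\,\Ex vv^\top$ satisfies $I/2\preceq\Sigma\preceq2I$.

If $d'\le d/g$, apply Lemma~\ref{lem:settle} with $U=\RR^{d'}$. Every pair is visible, so we can take $h=1/2$. From now on assume $d'>d/g$, and set
\[
\ell=2\lceil g^2/2\rceil,\qquad L=\ell^2,\qquad\delta=g^{-7}.
\]

\paragraph{A one-way protocol.}
The row player sends messages for at most $L$ steps. The \emph{history} before a step consists of all earlier messages and public samples.

At each step, $\ell$ rows $u_1,\dots,u_\ell$ are sampled publicly and independently from the conditional distribution of the row given the history. Write $u_0$ for the actual row. Given the history, $u_0,\dots,u_\ell$ are independent and identically distributed. Let $r_j$ be the residual of $u_j$ with respect to the span of the other $\ell$ rows.
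\begin{itemize}
\item If some $r_j$ is thick, she sends ``stop'' and the protocol ends. Let $r^*$ be the lexicographically first thick vector among $r_0,\dots,r_\ell$. The stopping event and $r^*$ are symmetric in the $\ell+1$ rows.
\item Otherwise, she sends the class of $u_0$ from Lemma~\ref{lem:classes} for $U=\mathrm{span}(u_1,\dots,u_\ell)$. She also sends a net point $\widetilde r$ close to $r_0$ from Lemma~\ref{lem:thin}. A column $v$ is \emph{decided} if $|q(v)+\inp{\widetilde r}v|\ge d^{-2}/2$. Its predicted sign is the sign of this expression at the first step that decides it.
\end{itemize}
On non-exceptional pairs, $q(v)+\inp{\widetilde r}v$ is within $d^{-2}/4$ of $X_{u_0}(v)$. So, apart from exceptional pairs, every prediction is correct and every $d^{-2}$-visible pair is decided.

Draw the samples for all possible message sequences in advance, and call this collection $R$. It is independent of $(x,y)$, and we include it in all labels below. Given $R$, the sequence of messages, or \emph{transcript}, is a function of $x$. It takes at most $e^W$ values, where
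\[
W=O\bigl(L(\ell\log d+\delta d\log^2d)\bigr)=O(d\log^2d/g^3).
\]

\paragraph{Case 1: the protocol stops with probability at least $1/3$.}
Set $r^*=0$ if there is no stop. Then $r^*$ is a function of $(x,R)$, and $\Pr[|\inp{r^*}v|\ge d^{-3}]\ge\delta/3$.

Apply Proposition~\ref{prop:bounded} to $\inp{r^*}v$, with $\gamma=d^{-3}$, and let $\omega$ be the label. Its conditional probability given $(r^*,v)$ factors into a function of $r^*$ and a function of $v$. So $(\omega,R)$ is a decomposition for $(x,y)$. Its cost is
\[
I(x,y;\omega\mid R)\le I(r^*,v;\omega)=O(d\log^2d/g^{10}).
\]
Let $f$ be the probability that $\omega$ is large. By property (a), $f\ge\delta/4$.

When $\omega$ is large, reveal the transcript. If it ends with ``stop'', apply Lemma~\ref{lem:settle}, with $U$ the span of the last $\ell$ public samples.

By property (b), with probability at least $f/2$ the label is large and $|\inp{r^*}v|\ge d^{-8}$. On this event, Lemma~\ref{lem:copies} shows that one of the $\ell+1$ rows of the last step is $d^{-9}$-visible with $v$, relative to the span of the others. Condition on the history before that step, on the multiset of these rows, and on $v$ and $\omega$. The label depends on the rows only through $r^*$, so each of them is equally likely to be the actual row. The settled mass is therefore at least
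\[
\frac f{2(\ell+1)}-O(d^{-4})\ge h:=\frac f{3(\ell+1)}=\Omega(g^{-9}).
\]
The total cost is $O(d\log^2d/g^{10}+fW)$. Since $\ell W=O(d\log^2d/g)$, this is $O(h\,d\log^2d/g)$.

\paragraph{Case 2: the protocol stops with probability less than $1/3$.}
Let $D_i$ be the set of columns decided before step $i$, and let $D$ be the final set. Define
\[
\Lambda_i=d'\,\Ex_v[vv^\top\1_{D_i}(v)],\qquad\Lambda=d'\,\Ex_v[vv^\top\1_D(v)].
\]
These matrices increase with $i$ and are at most $\Sigma$. They are determined by $R$ and the transcript. Let $\tau_t(\Lambda)$ be the sum of the $t$ largest eigenvalues of $\Lambda$. We claim that some integer $1\le t\le d'$ satisfies
\begin{equation}\label{eq:eigen}
\Ex\,\tau_t(\Lambda)=\Omega\bigl(\max(g\sqrt t,\ t/\ell)\bigr).
\end{equation}

Call a matrix \emph{saturated} if at least $\ell/2$ of its eigenvalues are at least $1/4$. If $\Lambda$ is saturated with probability at least $1/3$, then $t=\ell/2$ satisfies \eqref{eq:eigen}. Otherwise, with probability at least $1/3$, all $L$ steps are completed and no $\Lambda_i$ is saturated.

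Fix a history before step $i$ for which $\Lambda_i$ is not saturated. Let $\mathcal E$ be the event that step $i$ does not stop. Let $\Pi_i$ project onto an $(\ell+1)$-dimensional subspace containing $u_0,\dots,u_\ell$, chosen symmetrically in these rows. The matrix $\Sigma-\Lambda_i$ is positive semidefinite, and fewer than $\ell/2$ of its eigenvalues are below $1/4$. Hence
\[
d'\,\Ex_v\bigl[|\Pi_iv|^2\,\1(v\notin D_i)\bigr]=\Tr\Pi_i(\Sigma-\Lambda_i)\ge(\ell+1)/8 .
\]
Columns with $|\Pi_iv|<1/d$ contribute at most $1/d$ to this quantity. For every other column, one of the $\ell+1$ rows is $d^{-2}$-visible. This is immediate if the rows are linearly dependent. Otherwise it follows from Lemma~\ref{lem:copies} with $w=\Pi_iv/|\Pi_iv|$.

The event $\mathcal E$, the projection $\Pi_i$, and the set $D_i$ are unchanged when the rows are permuted. So at least a $1/(\ell+1)$ share of the expected weight belongs to columns that are visible with $u_0$. On $\mathcal E$, these columns become decided, apart from an exceptional set of measure at most $d^{-10}$. Given the history, we conclude that
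\[
\Ex\bigl[\1_{\mathcal E}\Tr\Pi_i(\Lambda_{i+1}-\Lambda_i)\bigr]
\ge\Pr[\mathcal E]\Bigl(\frac{(\ell+1)/8-1/d}{\ell+1}-d^{-9}\Bigr)\ge\frac{\Pr[\mathcal E]}9 .
\]
Average over the histories and sum over $i$. The expected total of $\Tr\Pi_i(\Lambda_{i+1}-\Lambda_i)$ over the completed steps is at least $L/27$.

The ranges of the $\Pi_i$ together span at most $t=L(\ell+1)\le d'$ dimensions, and each increment $\Lambda_{i+1}-\Lambda_i$ is positive semidefinite. So this total is at most $\tau_t(\Lambda)$. Since $g\sqrt t$ and $t/\ell$ are both $O(L)$, this proves \eqref{eq:eigen}.

\paragraph{The subspace test.}
We finish Case 2 by turning \eqref{eq:eigen} into a decomposition. Let $\Pi$ project onto $t$ top eigenvectors of $\Lambda$. Given $R$, it is a function of the transcript. Put
\[
\alpha=t^{-1/4}\Pi,\qquad\beta=t^{1/4}vv^\top,\qquad\phi=\inp\alpha\beta=|\Pi v|^2\in[0,1],
\]
where matrices carry the Frobenius inner product. Generate a label as follows.
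\begin{itemize}
\item With probability $e^{-\phi}$, output $z=\alpha-\beta+Z$, where $Z$ is a matrix of independent standard Gaussians.
\item Otherwise, output the transcript together with the predicted sign of $v$, or with the symbol ``undecided''.
\end{itemize}
In the first branch, the density of the label is proportional to
\[
e^{-\inp\alpha\beta}e^{-\normF{z-\alpha+\beta}^2/2}
=e^{-\normF z^2/2}\cdot e^{\inp z\alpha-\normF\alpha^2/2}\cdot e^{-\inp z\beta-\normF\beta^2/2}.
\]
This factors into a function of $x$ and a function of $y$. In the second branch the transcript fixes $\Pi$, so $1-e^{-\phi}$ depends only on $y$. Thus all pieces are product distributions.

To bound the cost, use as reference distribution the equal mixture of the standard Gaussian and the uniform distribution on the at most $3e^W$ labels of the second branch. We have $\normF{\alpha-\beta}^2\le2\sqrt t$, and the second branch has probability at most $\Ex\phi\le2t/d'$. So the cost is at most
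\[
\log2+\sqrt t+\frac{2t}{d'}(W+\log3).
\]

The probability of taking the second branch with a decided column is at least
\[
\tfrac12\Ex[\phi\,\1_D(v)]=\frac{\Ex\,\tau_t(\Lambda)}{2d'} .
\]
Wrong predictions have total probability at most $Ld^{-10}$. So, apart from mass $O(Ld^{-10})$, the pieces with a predicted sign have error probability at most $\eta$ and are settled by a constant matrix. By \eqref{eq:eigen}, the settled mass is at least some
\[
h=\Omega\bigl(\max(g\sqrt t,\ t/\ell)/d'\bigr)=\Omega(g/d).
\]
The ratio of the cost to $h$ is $O(d/g+\ell W)=O(d\log^2d/g)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:approx}}

\paragraph{Iterating the key step.}
Apply Lemma~\ref{lem:key} repeatedly to all unsettled pieces. Each round settles an $\Omega(d^{-2})$ fraction of the remaining mass, so after finitely many rounds the unsettled mass is at most $\eta$. Each application costs $O(d\log^2d/g)$ per unit of mass settled, and the total settled mass is at most $1$. The resulting decomposition $\omega$ therefore has cost
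\[
K=O(d^{149/150}\log^2d)=O(d^{0.995}).
\]

\paragraph{Averaging the pieces.}
Let $G_\omega$ be the approximating matrix on a settled piece, and let $G_\omega=0$ on the other pieces. Then $\Ex(\sign M-G_\omega)^2\le21\eta$.

Write $\varphi_\omega=\mu_\omega/\mu$ and $\psi_\omega=\nu_\omega/\nu$, so that $\Ex\log\varphi_\omega(x)+\Ex\log\psi_\omega(y)=K$. The negative part of each logarithm has expectation at most $1$. Put $K'=(K+2)/\eta$. By Markov's inequality, the probability that $\varphi_\omega(x)$ or $\psi_\omega(y)$ exceeds $e^{K'}$ is at most $\eta$. Obtain $G'_\omega$ from $G_\omega$ by setting these rows and columns to zero, and define
\[
\overline G(x,y)=\Ex\bigl[G'_\omega(x,y)\mid x,y\bigr]=\Ex_\omega\bigl[\varphi_\omega(x)\psi_\omega(y)G'_\omega(x,y)\bigr].
\]
By Jensen's inequality, $\Ex_{\mu\times\nu}(\sign M-\overline G)^2\le22\eta$.

Take singular values with respect to $L_2(\mu)$ and $L_2(\nu)$. Each matrix $\varphi_\omega\psi_\omega G'_\omega$ has rank at most $d^k$. Its $L_2(\mu\times\nu)$ norm is at most $e^{K'}\norm{G_\omega}_{L_2(\mu_\omega\times\nu_\omega)}\le2e^{K'}$. Hence the singular values of $\overline G$ sum to at most $\Delta=2d^{k/2}e^{K'}$.

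Discard the singular values below $\eta/\Delta$, whose squares sum to at most $\eta$. The resulting matrix $G$ satisfies
\[
\rank G\le\Delta^2/\eta=\exp\bigl(O(d^{0.995})\bigr),\qquad\Ex_{\mu\times\nu}(\sign M-G)^2\le46\eta .
\]
Rescaling $\eta$ proves the theorem for large $d$. Smaller $d$ are covered by increasing the implied constant.\qed

\end{document}
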